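\documentclass{amsart}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fct}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\III}{\mathrm{III}}

\title{On Poisson boundaries and their Krieger types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Avraham-Re'em and Bj\"orklund proved that an ergodic stationary action preserves its probability measure or has type \(\III\). They asked which types \(\III_\lambda\) occur among Poisson boundaries, and in particular whether \(\III_0\) does.

We show that every type \(\III_\lambda\), \(0\le\lambda\le1\), occurs for a symmetric random walk on every countable group that has a nontrivial Poisson boundary at all. If the group is also amenable, then every ergodic flow is the Krieger flow of one of its Poisson boundaries. For free groups this last statement fails. The main tool is an intrinsic description of Poisson boundaries: a nonsingular action of a locally compact second countable group is the Poisson boundary of some admissible random walk if and only if it is amenable and strongly approximately transitive.

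We also prove Harnack's inequality for all compactly supported admissible measures, removing an \(L^p\)-hypothesis of the same authors.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Let \(G\) be a locally compact second countable (lcsc) group with an admissible probability measure \(\theta\). A probability measure \(\mu\) on a \(G\)-space is stationary if \(\theta\ast\mu=\mu\), the basic example being the harmonic measure on the Poisson boundary of \((G,\theta)\). Stationary measures are quasi-invariant, and this paper concerns their place in Krieger's classification of nonsingular actions.

Avraham-Re'em--Bj\"orklund \cite[Thms.~1.1, 1.2]{AB} showed that an ergodic stationary action which is not probability preserving must be of type \(\III\). In the opposite direction, assuming that a stationary action of type \(\III_1\) exists, they obtained stationary actions of all types \(\III_\lambda\) as skew products \cite[Prop.~5.1]{AB}. The Krieger flows of these actions preserve a probability measure, and the nontrivial skew products are not boundaries. They then asked which types occur among Poisson boundaries, and whether \(\III_0\) ever does \cite[Problem~5.2]{AB} (cf.\ \cite[\S4.4]{BN}). For finitely supported walks on hyperbolic groups, type \(\III_0\) was excluded by Izumi--Neshveyev--Okayasu \cite{INO}.

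\smallskip

Our first result answers this question for each countable group. Recall that a group is ICC if all its nontrivial conjugacy classes are infinite, and hyper-FC-central if it has no nontrivial ICC quotient. For finitely generated groups the latter means virtually nilpotent.

\begin{thm}\label{mthm:types}
Let \(G\) be a countable group which is not hyper-FC-central. Then for every \(0\le\lambda\le1\) there is a symmetric, fully supported probability measure on \(G\) whose Poisson boundary is of type \(\III_\lambda\).
\end{thm}

The hypothesis is necessary. All Poisson boundaries of a hyper-FC-central group are trivial \cite{LZ,J04}, so all its stationary actions are probability preserving. That every other countable group has a nontrivial Poisson boundary is the theorem of Frisch--Hartman--Tamuz--Vahidi Ferdowsi \cite{FHTV}, and Erschler--Kaimanovich \cite{EK} described such boundaries explicitly.

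\smallskip

Type \(\III_0\) consists of many orbit equivalence classes, distinguished by the Krieger flow, so one may ask for all flows rather than all types. Here the answer depends on the group.

\begin{thm}\label{mthm:flows}
Let \(G\) be a countable amenable group which is not hyper-FC-central. Then every ergodic hyperfinite equivalence relation of type \(\III\) is isomorphic to the orbit relation of the Poisson boundary of some fully supported probability measure on \(G\). Consequently, every ergodic nonsingular flow is the Krieger flow of a Poisson boundary of \(G\).

In contrast, there is a conservative ergodic flow which is not the Krieger flow of the Poisson boundary of any admissible measure on a finitely generated nonabelian free group.
\end{thm}

Thus the dichotomy of \cite{AB} is the only general restriction on the orbit structure of an amenable ergodic stationary action. This is already visible on the Poisson boundaries of one group, such as the lamplighter group.

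\smallskip

We do not compute any harmonic measure. We first build an action of the desired type and only then find a random walk for it. Poisson boundaries are amenable by Zimmer \cite{Z}, and strongly approximately transitive (SAT) by Jaworski \cite{J94,J95}. We prove that these two properties characterize them. The definitions are given in Section~\ref{sct:fund}.

\begin{thm}\label{mthm:char}
For a nonsingular action of an lcsc group \(G\) on \((X,\mu)\), the following are equivalent:
\begin{enumerate}
\item There are an admissible probability measure \(\theta\) on \(G\) and a probability measure \(\nu\sim\mu\) such that \((X,\nu)\) is the Poisson boundary of \((G,\theta)\).
\item The action is amenable and SAT.
\end{enumerate}
In this case \(\theta\) can be taken equivalent to Haar measure, with \(\|\nu-\mu\|\) arbitrarily small. It can moreover be taken symmetric if and only if the action is two-sided SAT.
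\end{thm}

The closest earlier results concern walks whose steps depend on time. Connes--Woods \cite{CW} showed that the boundaries of such walks are amenable and approximately transitive, and the converse is due to Elliott--Giordano \cite{EG99}. With matrix-valued walks one obtains all amenable actions \cite{EG93,AEG}. Those constructions do not give a stationary measure, whereas Theorem~\ref{mthm:char} uses a single step distribution. When \(X\) is a point, it reduces to the theorem of Kaimanovich--Vershik and Rosenblatt \cite{KV,R}. For quasiconformal measures on boundaries of hyperbolic spaces, the problem of finding a random walk was treated by Connell--Muchnik \cite{CM}.

\smallskip

Our last result is independent of the others and concerns the regularity of the Radon--Nikodym cocycle. Following \cite{AB}, let \(\mathfrak m_\theta(g)\) be the supremum of \(u(g)\) over all positive \(\theta\)-harmonic functions with \(u(e)=1\). Its finiteness, which is Harnack's inequality, is proved in \cite[Thm.~1.3]{AB} for compactly supported \(L^p\)-densities with \(p>1\). We obtain the endpoint \(p=1\).

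\begin{thm}\label{mthm:Harnack}
If \(\theta\) is a compactly supported admissible probability measure on an lcsc group \(G\), then \(\mathfrak m_\theta\) is bounded on compact sets. Consequently, \((G,\theta)\) has a universal compact Radon--Nikodym model in the sense of \cite{AB}.
\end{thm}

\subsubsection*{Organization}
Section~\ref{sct:fund} collects definitions and quoted results. Theorem~\ref{mthm:char} is proved in Section~\ref{sct:char}, and is applied to prove Theorem~\ref{mthm:types} in Section~\ref{sct:types} and Theorem~\ref{mthm:flows} in Section~\ref{sct:flows}. Section~\ref{sct:Harnack} proves Theorem~\ref{mthm:Harnack}.

\section{Fundamentals}\label{sct:fund}

\subsection{Random walks}

Let \(G\) be an lcsc group with identity \(e\) and left Haar measure \(m_G\). We identify \(L^1(G)\) with the absolutely continuous finite signed measures, and write \(\Prob(G)\) for the probability measures among them. The total variation norm is denoted by \(\|\cdot\|\), convolution of measures by \(\ast\), the image of \(a\) under inversion by \(\check a\), and the uniform probability measure on a finite set \(S\) by \(\upsilon_S\). A measure \(\theta\in\Prob(G)\) is {\bf admissible} if its support generates a dense subsemigroup.

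A {\bf nonsingular \(G\)-space} \((X,\mu)\) is a standard Borel \(G\)-space with a quasi-invariant probability measure. We write \(\Prob(\mu)\) for the probability measures \(\sigma\ll\mu\), and \(\mu_A\) for the normalized restriction of \(\mu\) to \(A\). For a finite measure \(a\) on \(G\) put \(a\ast\sigma=\int g\sigma\,da(g)\). The map \(g\mapsto g\sigma\) is norm continuous for every \(\sigma\in\Prob(\mu)\).

A measurable function \(u\) on \(G\) is {\bf \(\theta\)-harmonic} if \(u(g)=\int u(gh)\,d\theta(h)\) for all \(g\). Bounded harmonic functions are continuous. The {\bf Poisson boundary} of \((G,\theta)\) is the unique stationary space \((X,\nu)\) whose Poisson transform
\[P\phi(g)=\int_X\phi\,d(g\nu)\]
is an isometry of \(L^\infty(\nu)\) onto the space of bounded \(\theta\)-harmonic functions. Unless it is a point it is not probability preserving, and hence it is of type \(\III\) \cite[Thm.~1.2]{AB}.

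\subsection{SAT and amenable actions}

A nonsingular \(G\)-space \((X,\mu)\) is {\bf SAT} if for every set \(A\) of positive measure there are \(g_n\in G\) with \(g_n\mu(A)\to1\). We call it {\bf two-sided SAT} if for all sets \(A,A'\) of positive measure there are \(g_n\in G\) with
\[g_n\mu(A)\to1\quad\text{and}\quad g_n^{-1}\mu(A')\to1.\]
By absolute continuity, \(g_n\mu(A)\to1\) implies \(g_n\sigma(A)\to1\) for all \(\sigma\in\Prob(\mu)\). So both properties depend only on the measure class. Both imply ergodicity. The first half of the next fact is due to Jaworski \cite{J94,J95}.

\begin{fct}\label{fct:SAT}
Let \(\sigma,\sigma',\rho,\rho'\in\Prob(\mu)\) and \(\epsilon>0\). If \((X,\mu)\) is SAT, there is \(a\in\Prob(G)\) with \(\|a\ast\sigma-\rho\|<\epsilon\). If it is two-sided SAT, one can also require \(\|\check a\ast\sigma'-\rho'\|<\epsilon\). In the latter case there is also a symmetric \(a\) with \(\|a\ast\sigma-\rho\|<\epsilon\).
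\end{fct}

\begin{proof}
If the second claim fails, the Hahn--Banach theorem gives \(\phi,\phi'\in L^\infty(\mu)\) and \(c>0\) with
\[(a\ast\sigma)(\phi)+(\check a\ast\sigma')(\phi')\le\rho(\phi)+\rho'(\phi')-c\quad\text{for all }a\in\Prob(G).\]
By continuity this also holds for point masses \(a=\delta_g\). That contradicts the two-sided SAT property for \(A=\{\phi\ge\rho(\phi)\}\) and \(A'=\{\phi'\ge\rho'(\phi')\}\). For the first claim omit the primed terms. For the last, take \(\sigma'=\sigma\), \(\rho'=\rho\) and pass to \((a+\check a)/2\).
\end{proof}

We use the following results on Zimmer's amenability.

\begin{fct}\label{fct:amen}
Let \((X,\mu)\) be an ergodic nonsingular \(G\)-space.
\begin{enumerate}
\item If it is a Poisson boundary, then it is amenable \cite{Z}.
\item If it is amenable, there are Borel maps \(p^n:X\to\Prob(G)\) such that for every \(a\in\Prob(G)\),
\[\int_G\int_X\|gp^n_x-p^n_{g.x}\|\,d\mu(x)\,da(g)\longrightarrow0\]
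\cite[\S3.2, \S4.2]{ADR}.
\item If \(G\) is countable, the orbit relation is hyperfinite, and almost all stabilizers are amenable, then the action is amenable \cite{AEG}.
\end{enumerate}
\end{fct}

\subsection{Krieger's invariants}

Let \(G\) be countable and \((X,\mu)\) ergodic, and put \(\alpha_g=-\log(dg^{-1}\mu/d\mu)\). The {\bf ratio set} consists of those \(r>0\) such that for every set \(A\) of positive measure and every \(\epsilon>0\), there is \(g\) for which \(|e^{-\alpha_g}-r|<\epsilon\) on a positive measure subset of \(A\cap g^{-1}.A\). It is a closed subgroup of \(\mathbb R_{>0}\). An action of type \(\III\) has type \(\III_0\), \(\III_\lambda\) with \(0<\lambda<1\), or \(\III_1\), according as the ratio set is \(\{1\}\), \(\lambda^{\mathbb Z}\), or \(\mathbb R_{>0}\). The {\bf Krieger flow} is induced by translation in \(t\) on the space of ergodic components of the Maharam extension
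\[g.(x,t)=(g.x,t+\alpha_g(x)),\quad(x,t)\in X\times\mathbb R.\]
Both invariants depend only on the orbit relation and the measure class, and are unchanged by restricting the relation to a set of positive measure. For these and the following facts see \cite{K,DS}.

\begin{fct}\label{fct:Krieger}
\leavevmode
\begin{enumerate}
\item The Krieger flow gives a bijection, up to isomorphism, between ergodic hyperfinite relations of type \(\III\) and ergodic nonsingular flows other than the translation flow on \(\mathbb R\).
\item If \(\mathcal R\) is an ergodic relation of type \(\III\), then between any two sets of positive measure there is a Borel bijection (mod \(0\)) with graph in \(\mathcal R\).
\end{enumerate}
\end{fct}

\section{A characterization of Poisson boundaries}\label{sct:char}

The two hypotheses of Theorem~\ref{mthm:char} enter through the following lemma. Its first inequality will produce a stationary measure, and the second will account for all bounded harmonic functions.

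\begin{lem}\label{lem:eta}
Let \((X,\mu)\) be amenable and SAT. For every \(\sigma\in\Prob(\mu)\), finite set \(\mathcal F\subset L^1(G)\) and \(\epsilon>0\), there is \(\eta\in\Prob(G)\), equivalent to \(m_G\), such that
\[\|\eta\ast\sigma-\mu\|<\epsilon\quad\text{and}\quad\|f\ast\eta\|<\|f\ast\mu\|+\epsilon\ \text{ for all }f\in\mathcal F.\]
If \((X,\mu)\) is two-sided SAT, then \(\eta\) can be taken symmetric.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:eta}]
By Fact~\ref{fct:amen}(2), choose \(p:X\to\Prob(G)\) with
\[\int_G\int_X\|gp_x-p_{g.x}\|\,d\mu(x)\,d|f|(g)<\epsilon,\quad f\in\mathcal F.\]
For a finite signed measure \(\xi\ll\mu\), let \(\Lambda\xi\) be the image of \(dp_x(h)\,d\xi(x)\) under \((h,x)\mapsto(h,h^{-1}.x)\). Then \(\Lambda\) is a linear contraction into \(L^1(m_G\otimes\mu)\), and the action map \(G\times X\to X\) sends \(\Lambda\xi\) to \(\xi\).

Let \(G\) act on \(G\times X\) by left translation of the first coordinate only. The measures \(g\Lambda\mu\) and \(\Lambda(g\mu)\) are the images of \(d(gp_x)(h)\,d\mu(x)\) and \(dp_{g.x}(h)\,d\mu(x)\) under the same map \((h,x)\mapsto(h,h^{-1}g.x)\). Hence \(\|g\Lambda\mu-\Lambda(g\mu)\|\le\int\|gp_x-p_{g.x}\|\,d\mu(x)\). Integrating against \(f\in\mathcal F\) gives \(\|f\ast\Lambda\mu\|<\|f\ast\mu\|+\epsilon\).

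By martingale convergence there is a finite partition \(\{A_i\}\) of \(X\) into sets of positive measure such that the measures \(b_i:=\Lambda\mu(\,\cdot\times A_i)\) on \(G\) satisfy \(\|\Lambda\mu-\sum_ib_i\otimes\mu_{A_i}\|<\epsilon/2\). Discard the indices with \(b_i=0\). Then \(\sum_i\|b_i\|=1\), and
\begin{equation}\label{eq:bi}
\Big\|\mu-\sum\nolimits_ib_i\ast\mu_{A_i}\Big\|<\epsilon/2,\qquad\sum\nolimits_i\|f\ast b_i\|\le\|f\ast\Lambda\mu\|<\|f\ast\mu\|+\epsilon.
\end{equation}
By Fact~\ref{fct:SAT} there are \(a_i\in\Prob(G)\) with
\begin{equation}\label{eq:ai}
\|a_i\ast\sigma-\mu_{A_i}\|<\epsilon/2.
\end{equation}
By \eqref{eq:bi} and \eqref{eq:ai}, the measure \(\eta:=\sum_ib_i\ast a_i\) satisfies the required inequalities.

In the two-sided case put \(\sigma_j:=\check b_j\ast\sigma/\|b_j\|\). Fact~\ref{fct:SAT}, applied once for each pair \(i\le j\), gives \(a_{ij}\in\Prob(G)\) with \(a_{ji}=\check a_{ij}\) and \(\|a_{ij}\ast\sigma_j-\mu_{A_i}\|<\epsilon/2\) for all \(i,j\). Then \(a_i:=\sum_ja_{ij}\ast\check b_j\) satisfies \eqref{eq:ai}, and \(\eta=\sum_{i,j}b_i\ast a_{ij}\ast\check b_j\) is symmetric.

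Since the inequalities are strict, we may finally mix into \(\eta\) a small multiple of a symmetric probability measure equivalent to \(m_G\).
\end{proof}

The measure \(\theta\) will be an infinite convex combination of successively chosen measures, as in \cite{KV,R}, and we test harmonic functions against \(L^1(G)\) in the spirit of \cite{W}. The additional point is that the stationary measure is built at the same time, using the resolvents of the partial sums.

\begin{proof}[Proof of Theorem~\ref{mthm:char}]
Assume (2). Fix \(\epsilon>0\), put \(\epsilon_k=2^{-k-1}\epsilon\), and let \((f_i)_{i\ge0}\) be dense in \(L^1(G)\). Given \(k\ge0\) and \(\eta_1,\dots,\eta_k\in\Prob(G)\), define
\[\theta_k:=\sum\nolimits_{j=1}^k2^{-j}\eta_j,\qquad\gamma_k:=2^{-k}\sum\nolimits_{n\ge0}\theta_k^{\ast n},\qquad\nu_k:=\gamma_k\ast\mu.\]
As \(\|\theta_k\|=1-2^{-k}\), the measure \(\gamma_k\) has mass one, so \(\nu_k\in\Prob(\mu)\). Also \(\nu_0=\mu\), and
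\begin{equation}\label{eq:res}
(\delta_e-\theta_k)\ast\gamma_k=\gamma_k\ast(\delta_e-\theta_k)=2^{-k}\delta_e.
\end{equation}
Let \(\eta_{k+1}\) be given by Lemma~\ref{lem:eta} for \(\sigma=\nu_k\), the set \(\{f_i\ast\gamma_j:i,j\le k\}\), and \(\epsilon_k\). Put \(\theta:=\sum_{j\ge1}2^{-j}\eta_j\). It is equivalent to \(m_G\), and in the two-sided case we may take it symmetric.

We first find the stationary measure. By \eqref{eq:res},
\[(\delta_e-\theta_{k+1})\ast(\nu_{k+1}-\nu_k)=2^{-k-1}(\eta_{k+1}\ast\nu_k-\mu),\]
and convolving with \(\gamma_{k+1}\) gives
\[\nu_{k+1}-\nu_k=\gamma_{k+1}\ast(\eta_{k+1}\ast\nu_k-\mu).\]
This has norm less than \(\epsilon_k\), so \(\nu_k\) converges in norm to some \(\nu\in\Prob(\mu)\) with \(\|\nu-\mu\|<\epsilon\). Passing to the limit in \(\nu_k=\theta_k\ast\nu_k+2^{-k}\mu\) yields \(\nu=\theta\ast\nu\). In particular \(\nu\) is quasi-invariant, and \(\nu\sim\mu\) by ergodicity.

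The Poisson transform of \((X,\nu)\) is isometric by the SAT property. To see that it is onto, let \(u\) be a bounded \(\theta\)-harmonic function and write \(\langle f,u\rangle=\int u\,df\). Write \(\theta=\theta_k+2^{-k}\zeta_k\), so that \(\zeta_k\) is a convex combination of the \(\eta_j\) with \(j>k\). By harmonicity and \eqref{eq:res}, for all \(f\in L^1(G)\),
\[0=\langle f\ast\gamma_k\ast(\delta_e-\theta),u\rangle=2^{-k}\langle f-f\ast\gamma_k\ast\zeta_k,u\rangle.\]
Therefore, for \(k\ge i\),
\[|\langle f_i,u\rangle|\le\|u\|_\infty\sup\nolimits_{j>k}\|f_i\ast\gamma_k\ast\eta_j\|\le\|u\|_\infty\big(\|f_i\ast\nu_k\|+\epsilon_k\big).\]
Letting \(k\to\infty\) and using density, we get \(|\langle f,u\rangle|\le\|u\|_\infty\|f\ast\nu\|\) for all \(f\in L^1(G)\). So \(f\ast\nu\mapsto\langle f,u\rangle\) is a well-defined bounded functional on a subspace of \(L^1(\nu)\). By the Hahn--Banach theorem it is represented by some \(\phi\in L^\infty(\nu)\). Then \(\langle f,u\rangle=\langle f,P\phi\rangle\) for all \(f\), and \(u=P\phi\) by continuity. This proves (1).

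Conversely, assume (1). The action is amenable by Fact~\ref{fct:amen}(1), and SAT because \(\|P\mathbf 1_A\|_\infty=1\) whenever \(\nu(A)>0\). Suppose that \(\theta\) is symmetric, let \((z_n)\) be the random walk, and let \(0<\epsilon<1\). The martingale \(z_n\nu(A)\) converges to the indicator of an event of probability \(\nu(A)\). So the event \(\{z_{2n}\nu(A)>1-\epsilon\}\) has probability \(\nu(A)+o(1)\), and up to probability \(o(1)\) it depends only on the first \(n\) increments. By symmetry, the same holds for \(\{z_{2n}^{-1}\nu(A')>1-\epsilon\}\), with \(\nu(A')\) and the last \(n\) increments. If \(\nu(A)\nu(A')>0\), the two events intersect for large \(n\). This is the two-sided SAT property.
\end{proof}

\section{Poisson boundaries of arbitrary type}\label{sct:types}

Until the final proof of this section, \(G\) is a countably infinite ICC group. We shall prove the following.

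\begin{prop}\label{prop:types}
For every \(0\le\lambda\le1\) there is a free, two-sided SAT action of \(G\) of type \(\III_\lambda\) with hyperfinite orbit relation.
\end{prop}

\subsection{Switching elements}

A set \(C\subset G\) is {\bf \(F\)-separated} if the sets \(Fc\), \(c\in C\), are pairwise disjoint. The next lemma is a form of the existence of superswitching elements, due to \cite{FHTV} for amenable groups and to \cite{EK} in general. We include a proof.

\begin{lem}\label{lem:switch}
For all finite nonempty \(F,Q\subset G\) there are infinitely many \(s\in G\) such that \(\{e\}\), \(sQ\), \(s^{-1}Q\) are disjoint and their union is \(F\)-separated.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Call a set small if it is covered by finitely many cosets of subgroups of infinite index. Finite sets and centralizers of nontrivial elements are small, while \(G\) is not, by Neumann's lemma \cite{N}. It suffices that, for \(q,q'\in Q\), the set \(F^{-1}F\) contain none of the elements
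\[s^{\pm1}q,\qquad s^{\pm1}q'q^{-1}s^{\mp1}\ \ (q\ne q'),\qquad sq'q^{-1}s.\]
The first two requirements exclude a small set of \(s\). The third excludes the solutions of finitely many equations \(sxs=t\), that is, \((sx)^2=tx\). If \(tx\ne e\), then \(sx\) centralizes \(tx\), so the solutions form a small set. Otherwise they form a right translate of \(I:=\{g:g^2=e\}\).

If the lemma failed, \(G\) would thus be the union of a small set and of the sets \(Ix\), with \(x\) in a finite set \(E\). For \(x\ne y\) the set \(Ix\cap Iy\) is small: if \(g\) belongs to it, then \(gx^{-1}\) conjugates \(xy^{-1}\) to its inverse. Taking \(y\notin E\), we find that \(Iy\) is small. Then \(I\) is small, and hence so is \(G\), a contradiction.
\end{proof}

\subsection{Rank-one actions}

We use the nonsingular \((C,F)\)-construction; see \cite{DV} and the references there. Fix finite sets \(e\in K_0\subset K_1\subset\cdots\) exhausting \(G\). The data are a finite set \(F_0\ni e\) and probability measures \(\kappa_1,\kappa_2,\dots\) with finite supports \(C_n\ni e\), such that
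\[C_{n+1}\text{ is }F_n\text{-separated for all }n\ge0,\quad\text{where}\quad F_{n+1}:=K_nF_nC_{n+1}.\]
Embed \(X_n:=F_n\times C_{n+1}\times C_{n+2}\times\cdots\) into \(X_{n+1}\) by multiplying the first two coordinates, and let \(X:=\bigcup_nX_n\). For \(g\in G\) and \(x\in X\), write \(x=(f,c_{n+1},\dots)\in X_n\) with \(n\) so large that \(gf\in F_n\), and set \(g.x:=(gf,c_{n+1},\dots)\). This defines a free action with hyperfinite orbit relation.

The sets \([f]_n:=\{f\}\times C_{n+1}\times\cdots\), \(f\in F_n\), are the {\bf levels} of \(X_n\). Let \(\beta_n:=\delta_e\otimes\kappa_{n+1}\otimes\kappa_{n+2}\otimes\cdots\), a probability measure on \([e]_n\). Then
\[\beta_n=\kappa_{n+1}\ast\beta_{n+1}.\]
Define probability measures \(a_n\) with support \(F_n\) by
\[a_0:=\upsilon_{F_0},\qquad a_{n+1}:=(1-2^{-n-1})\,a_n\ast\kappa_{n+1}+2^{-n-1}\upsilon_{F_{n+1}},\]
and put \(q_n:=\check a_n\ast a_n\). Note that \(F_n\), \(a_n\) and \(q_n\) are known before \(\kappa_{n+1}\) is chosen.

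The measures \(a_n\ast\beta_n\) converge in norm to a probability measure \(\mu\), with
\[\|\mu-a_n\ast\beta_n\|\le2^{1-n}\quad\text{and}\quad\mu\ge\prod\nolimits_{j\ge1}(1-2^{-j})\cdot a_n\ast\beta_n.\]
Each \(g\beta_n\), \(g\in G\), is a convex combination of the measures \(f\beta_m\), \(f\in F_m\), for large \(m\). So a set is \(\mu\)-null precisely when it is null for all \(g\beta_n\). Hence \(\mu\) is quasi-invariant, and it is equivalent to \(\beta_n\) on \([e]_n\).

\begin{lem}\label{lem:crit}
Suppose that for every \(\epsilon>0\) there is \(L>0\) such that, for infinitely many \(n\), some symmetric \(d_n\in\Prob(G)\) satisfies
\begin{equation}\label{eq:crit}
\big\|(d_n\ast q_n\ast\kappa_{n+1}-L\kappa_{n+1})^+\big\|\le\epsilon.
\end{equation}
Then \((X,\mu)\) is two-sided SAT and of type \(\III\).
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:crit}]
Let \(A,A'\) have positive measure. Since the levels generate the \(\sigma\)-algebra, there are \(E_n\subset F_n\) with \(\mu\big(A\triangle\bigcup_{f\in E_n}[f]_n\big)\to0\). Then \(a_n(E_n)\to\mu(A)\), and the normalized restriction \(b_n\) of \(a_n\) to \(E_n\) satisfies \((b_n\ast\beta_n)(X\setminus A)\to0\). Define \(b_n'\) from \(A'\) in the same way. For large \(n\) we have \(b_n,b_n'\le Ma_n\), where \(M:=2/\min\{\mu(A),\mu(A')\}\).

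Fix \(\epsilon\). For large \(n\) as in \eqref{eq:crit}, put \(\eta_n:=b_n\ast d_n\ast\check b_n'\). Then
\[\eta_n\ast a_n\ast\beta_n\le M\,b_n\ast(d_n\ast q_n\ast\kappa_{n+1})\ast\beta_{n+1},\]
and hence
\[(\eta_n\ast\mu)(X\setminus A)\le2^{1-n}+ML\,(b_n\ast\beta_n)(X\setminus A)+M\epsilon=M\epsilon+o(1).\]
As \(\check\eta_n=b_n'\ast d_n\ast\check b_n\), also \((\check\eta_n\ast\mu)(X\setminus A')\le M\epsilon+o(1)\). Thus some \(g\) satisfies
\[g\mu(X\setminus A)+g^{-1}\mu(X\setminus A')\le3M\epsilon.\]
Since \(M\) does not depend on \(\epsilon\), the action is two-sided SAT. By Fact~\ref{fct:amen}(3) and Theorem~\ref{mthm:char}, it is a Poisson boundary after an equivalent change of measure. Being free, it is not a point, so it has type \(\III\).
\end{proof}

Call a finitely supported measure {\bf \(\lambda\)-adic} if the ratio of any two of its nonzero weights lies in \(\lambda^{\mathbb Z}\).

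\begin{lem}\label{lem:ratio}
Suppose \((X,\mu)\) is ergodic. If all but finitely many \(\kappa_n\) are \(\lambda\)-adic, the ratio set is contained in \(\lambda^{\mathbb Z}\). If infinitely many \(\kappa_n\) have exactly two atoms, with ratio \(r\), the ratio set contains \(r\).
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:ratio}]
On \(([e]_n,\beta_n)\) the orbit relation is the tail relation of \(\prod_{m>n}(C_m,\kappa_m)\). Its Radon--Nikodym cocycle is a finite product of ratios of weights, which gives the first claim. For the second, let \(T_m\) flip the \(m\)-th coordinate of \([e]_0\), where \(m\) ranges over the given indices. Its derivative takes only the values \(r^{\pm1}\). Approximation by cylinders therefore gives \(\beta_0(A\triangle T_mA)\to0\) for every \(A\subset[e]_0\). If \(\beta_0(A)>0\), then for large \(m\) the \(T_m\)-invariant set \(A\cap T_mA\) has positive measure, and the derivative equals \(r\) on a positive measure part of it.
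\end{proof}

\subsection{The types \texorpdfstring{\(\III_\lambda\) with \(\lambda>0\)}{III-lambda with lambda positive}}

\begin{proof}[Proof of Proposition~\ref{prop:types} for \(\lambda>0\)]
Let first \(0<\lambda<1\), and start from any finite \(F_0\ni e\). Choose \((\epsilon_n)\) taking each of the values \(1/2,1/3,\dots\) at infinitely many even \(n\).

For even \(n\), let \(s\) be given by Lemma~\ref{lem:switch} for \(F_n\) and \(Q=\operatorname{supp}q_n\). Let \(w\) be the measure on \(Q\) whose weight at \(g\) is the largest integer power of \(\lambda\) not exceeding \(\epsilon_nq_n(g)/2\). Put
\[\kappa_{n+1}:=\frac{\delta_e+sw+s^{-1}w}{1+2\|w\|},\qquad d_n:=\frac{\delta_s+\delta_{s^{-1}}}2.\]
Then \(\kappa_{n+1}\) is \(\lambda\)-adic with \(F_n\)-separated support. From \(\lambda\epsilon_nq_n/2\le w\le\epsilon_nq_n/2\) we get
\[\kappa_{n+1}(e)\ge1-\epsilon_n\quad\text{and}\quad d_n\ast q_n\le\tfrac2{\lambda\epsilon_n}\,\kappa_{n+1}.\]
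By the first inequality, \(d_n\ast q_n\ast\kappa_{n+1}\) is at most \(d_n\ast q_n\) plus a measure of mass at most \(\epsilon_n\). So \eqref{eq:crit} holds with \(\epsilon=\epsilon_n\) and \(L=2/(\lambda\epsilon_n)\).

For odd \(n\), put \(\kappa_{n+1}:=(\delta_e+\lambda\delta_c)/(1+\lambda)\) with any \(c\notin F_n^{-1}F_n\). By Lemmas~\ref{lem:crit} and~\ref{lem:ratio}, the action is two-sided SAT with ratio set \(\lambda^{\mathbb Z}\).

For type \(\III_1\), use \(\lambda=1/2\) at the even steps, and alternate between the ratios \(1/2\) and \(1/3\) at the odd steps. The ratio set is then a closed subgroup containing \(2\) and \(3\), so it is \(\mathbb R_{>0}\).
\end{proof}

\subsection{The type \texorpdfstring{\(\III_0\)}{III-0}}

One cannot simply let \(\lambda\to0\) above, since the constant \(L\) would blow up. However, long initial segments of the construction satisfy \eqref{eq:crit} with \(L=1\).

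\begin{lem}\label{lem:segment}
Let \(F\ni e\) be finite, \(q\in\Prob(G)\) finitely supported, \(0<\lambda<1\) and \(\epsilon>0\). There are a symmetric \(d\in\Prob(G)\) and a \(\lambda\)-adic \(\kappa\in\Prob(G)\), whose support is \(F\)-separated and contains \(e\), such that
\[\|d\ast q\ast\kappa-\kappa\|<\epsilon.\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:segment}]
Run the type \(\III_\lambda\) construction with \(F_0=F\). Fact~\ref{fct:SAT} gives a symmetric \(d\), which we may take finitely supported, with \(\|d\ast q\ast\beta_0-\beta_0\|<\epsilon\). Choose \(n\) with \(\operatorname{supp}(d\ast q)\subset K_{n-1}\), and put \(\kappa:=\kappa_1\ast\dots\ast\kappa_n\). Multiplication is injective on \(F\times C_1\times\dots\times C_n\), so \(\kappa\) is \(\lambda\)-adic and its support is \(F\)-separated and contains \(e\). Both \(\kappa\) and \(d\ast q\ast\kappa\) are supported in \(F_n\), and the measures \(f\beta_n\), \(f\in F_n\), are mutually singular. Therefore
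\[\|d\ast q\ast\kappa-\kappa\|=\|(d\ast q\ast\kappa-\kappa)\ast\beta_n\|=\|d\ast q\ast\beta_0-\beta_0\|<\epsilon.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:types} for \(\lambda=0\)]
Start a new construction from \(F_0=\{e\}\). Let \(\kappa_{n+1}\) be given by Lemma~\ref{lem:segment} for \(F_n\), \(q_n\), \(\lambda_n:=2^{-2^n}\) and \(\epsilon=2^{-n}\). Lemma~\ref{lem:crit} applies with \(L=1\), so the action is two-sided SAT and of type \(\III\). For each \(n\), all \(\kappa_m\) with \(m>n\) are \(\lambda_n\)-adic. By Lemma~\ref{lem:ratio} the ratio set lies in \(\bigcap_n\lambda_n^{\mathbb Z}=\{1\}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:types}]
Let now \(G\) be any countable group which is not hyper-FC-central. Its hyper-FC-centre \(N\) is an amenable normal subgroup, and \(G/N\) is an infinite ICC group (see \cite{EK}). Apply Proposition~\ref{prop:types} to \(G/N\), and view the result as a \(G\)-space. It is still two-sided SAT and of type \(\III_\lambda\). All its stabilizers equal \(N\), so it is amenable by Fact~\ref{fct:amen}(3). Theorem~\ref{mthm:char} completes the proof.
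\end{proof}

\section{Krieger flows of Poisson boundaries}\label{sct:flows}

\subsection{Amenable groups}

In this subsection \(G\) is a countably infinite amenable ICC group, unless stated otherwise, and \(\mathcal R\) is an ergodic hyperfinite relation of type \(\III\) on \((X,\mu)\). All sets and maps are Borel, and null sets are ignored.

\begin{prop}\label{prop:flows}
There is a free SAT action of \(G\) whose orbit relation is isomorphic to \(\mathcal R\).
\end{prop}

The action will be an increasing limit of partial actions. A {\bf chart} is a subrelation of \(\mathcal R\), whose classes we call {\bf blocks}, together with a labelling \(\ell:X\to G\) which has finite range and is injective on each block. The block of \(x\) is denoted \([x]\). A chart defines a partial action by
\[g.x=y\quad\iff\quad y\in[x]\ \text{ and }\ \ell(y)=g\ell(x).\]
Multiplying all labels of a block on the right by one element does not change the partial action. So we may always give the label \(e\) to a prescribed transversal of the blocks. One chart {\bf extends} another if its partial action does.

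In a chart, \(g\sigma\) denotes the image of the restriction of \(\sigma\) to the domain of \(g\), and \(a\ast\sigma:=\sum_ga(g)\,g\sigma\). For \(\sigma,\rho\in\Prob(\mu)\), say that \(\sigma\) {\bf reaches \(\rho\) up to \(\epsilon\)} if
\[\|(\rho-a\ast\sigma)^+\|\le\epsilon\quad\text{for some }a\in\Prob(G).\]
This property persists in extensions. The set of such \(\rho\) is convex, and along with \(\rho\) it contains \(g\rho\) whenever \(g\) is defined \(\rho\)-a.e.

The {\bf enlargement} by a finite set \(\Omega\) replaces \(X\) by \(X\times\Omega\), and \(\mathcal R\) by its product with the full relation on \(\Omega\). Each set \(A\) becomes \(A\times\Omega\), each measure \(\sigma\) becomes \(\sigma\otimes\upsilon_\Omega\), and each block \([x]\) becomes the blocks \([x]\times\{\omega\}\), \(\omega\in\Omega\), with the old labels. The new relation is again ergodic, hyperfinite and of type \(\III\), and reaching is preserved. We keep the old notation for the enlarged objects.

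\begin{lem}\label{lem:reach}
Fix a chart, and let \(U,Z\) be disjoint unions of blocks. Let \(\sigma,\rho\in\Prob(\mu)\) satisfy \(\sigma(U)=\rho(Z)=1\), and let \(\epsilon>0\). After an enlargement, there is an extension of the chart in which \(\sigma\) reaches \(\rho\) up to \(\epsilon\), and the blocks outside \(U\cup Z\) are unchanged.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:reach}]
Choose transversals \(D\) and \(B\) of the blocks in \(U\) and \(Z\), give them the label \(e\), and put \(K:=\ell(X)\). We first treat the case \(\rho=\mu_B\), with error \(4\epsilon\).

\smallskip
\emph{Step 1: random injections.} Write \(\sigma=\sum_{v\in K}v\sigma_v\), where \(\sigma_v\ll\mu\) is carried by the part of \(D\) on which \(v\) is defined. Put \(\tau:=\sum_v\sigma_v\in\Prob(\mu)\). Partition \(B\) into \(k>|K|^2/\epsilon\) cells of equal measure. By Fact~\ref{fct:Krieger}(2), \(D\) can be mapped along \(\mathcal R\) into any set of positive measure. So, by the Hahn--Banach argument of Fact~\ref{fct:SAT}, the normalized measure on each cell is a norm limit of convex combinations of measures \(\phi\tau\), where \(\phi\) is an injection of \(D\) into that cell with graph in \(\mathcal R\). We obtain a random injection \(\phi:D\to B\), taking a finite number \(N\) of values, whose range lies in one uniformly distributed cell, and such that
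\begin{equation}\label{eq:phi}
\|\mathbb E[\phi\tau]-\mu_B\|<\epsilon.
\end{equation}
Choose a finite \(S\subset G\) with \(|S|>N/\epsilon^2\). By amenability there is a finite \(\Omega\subset G\) such that
\[\Omega^\circ:=\{g\in\Omega:(SK)^{-1}g\subset\Omega\}\quad\text{satisfies}\quad|\Omega^\circ|>(1-\epsilon)|\Omega|.\]
Let \((\phi_\omega)_{\omega\in\Omega}\) be independent copies of \(\phi\). Call \(\omega\) \emph{bad} if \(\phi_\omega\) uses the same cell as \(\phi_{\omega'}\) for some \(\omega'\ne\omega\) with \(K\omega\cap K\omega'\ne\emptyset\), and \emph{good} otherwise. Each \(\omega\) is bad with probability at most \(|K|^2/k<\epsilon\).

\smallskip
\emph{Step 2: averaging.} Consider the random probability measure on \(B\times G\) given by
\[\Theta:=\frac1{|S||\Omega|}\sum_{h\in S}\sum_{v\in K}\sum_{\omega\in\Omega}\phi_\omega\sigma_v\otimes\delta_{hv\omega}.\]
For \(g\in\Omega^\circ\), its part on \(B\times\{g\}\) is \(\Theta_g/|\Omega|\), where
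\[\Theta_g=\sum_{v\in K}\frac1{|S|}\sum_{h\in S}\phi_{(hv)^{-1}g}\,\sigma_v.\]
For fixed \(v\) the inner sum involves \(|S|\) independent copies of \(\phi\). By the Cauchy--Schwarz inequality, the expected \(\ell^1\)-distance between their empirical distribution and the law of \(\phi\) is at most \(\sqrt{N/|S|}<\epsilon\). Since \(\sum_v\|\sigma_v\|=1\), together with \eqref{eq:phi} this gives \(\mathbb E\|\Theta_g-\mu_B\|<2\epsilon\).

Let \(\Theta'\) be the sum of those terms of \(\Theta\) for which \(\omega\) is good and \(hv\omega\in\Omega\). The bad terms have expected total mass less than \(\epsilon\), and \(\upsilon_\Omega(\Omega\setminus\Omega^\circ)<\epsilon\). We can therefore fix a realization of \((\phi_\omega)\) with
\begin{equation}\label{eq:Theta}
\|(\mu_B\otimes\upsilon_\Omega-\Theta')^+\|\le4\epsilon.
\end{equation}

\smallskip
\emph{Step 3: the new chart.} By Lemma~\ref{lem:switch} choose \(s\) such that \(s\Omega\) is \(K\)-separated and \(Ks\Omega\cap K\Omega=\emptyset\). The latter condition excludes only finitely many \(s\). Enlarge by \(\Omega\). For each \(b\in B\), merge the following blocks into one:
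\begin{enumerate}
\item[(a)] the blocks \([b]\times\{\omega\}\) for all \(\omega\in\Omega\), giving \((v.b,\omega)\) the label \(vs\omega\);
\item[(b)] the blocks \([x]\times\{\omega\}\) with \(x\in D\), \(\omega\) good and \(\phi_\omega(x)=b\), giving \((v.x,\omega)\) the label \(v\omega\).
\end{enumerate}
By the choice of \(s\), the labels in (a) are distinct and differ from those in (b). In (b), each \(\omega\) occurs with at most one \(x\). Two different \(\omega,\omega'\) that occur both use the cell of \(b\), so \(K\omega\cap K\omega'=\emptyset\) by goodness. Thus we have a chart. It extends the old one, since the labels of each old block were multiplied on the right by a single element.

If \(x\in D\), \(\omega\) is good and \(hv\omega\in\Omega\), then in the new chart
\[(sh).(v.x,\omega)=(\phi_\omega(x),hv\omega)\]
whenever \(v.x\) is defined. Hence \(\upsilon_{sS}\ast(\sigma\otimes\upsilon_\Omega)\ge\Theta'\). By \eqref{eq:Theta}, \(\sigma\) reaches \(\mu_B\) up to \(4\epsilon\).

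\smallskip
\emph{Step 4: general \(\rho\).} Write \(\rho=\sum_vv\rho_v\) with \(\rho_v\) carried by \(B\), and approximate the densities of the \(\rho_v\) by simple functions. This gives a partition \(B=B_1\sqcup\dots\sqcup B_r\) such that \(\rho\) is within \(\epsilon/2\) of a convex combination of measures \(v\mu_{B_i}\), with \(v\) defined on all of \(B_i\). Let \(Z_i\) be the union of the blocks meeting \(B_i\). For \(i=1,\dots,r\) in turn, apply the case just proved, with total error \(\epsilon/2\), to the sets \(U\cup Z_1\cup\dots\cup Z_{i-1}\) and \(Z_i\). This is legitimate because the earlier applications do not change the blocks of \(Z_i\). At the end \(\sigma\) reaches every \(\mu_{B_i}\) up to \(\epsilon/2\), and so it reaches \(\rho\) up to \(\epsilon\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flows}]
Call a point \emph{spare} if its block is a singleton. Suppose that the spare points of a chart have positive measure. We claim that each of the following can be achieved by an enlargement and an extension, after which the spare points still have positive measure.
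\begin{enumerate}
\item Given \(g\in G\) and \(\epsilon>0\): the element \(g\) is defined outside a set of measure \(\epsilon\).
\item Given an automorphism \(T\) with graph in \(\mathcal R\) and \(\epsilon>0\): one has \(Tx\in[x]\) outside a set of measure \(\epsilon\).
\item Given \(\rho\in\Prob(\mu)\) and an integer \(M\ge3\): there are sets \(U,Z\), with \(\mu(U)\ge1-2/M\) and \(\rho(Z)\ge1/(2M)\), such that \(\mu_U\) reaches \(\rho_Z\) up to \(1/M\).
\end{enumerate}
In each case we first set aside a set \(W\) of spare points, of sufficiently small positive measure, and leave it untouched.

For (1), take a second small positive measure set \(W'\) of spare points, disjoint from \(W\). By Fact~\ref{fct:Krieger}(2), the set of \(x\notin W\cup W'\) at which \(g\) is undefined has an injection \(\psi\) into \(W'\) with graph in \(\mathcal R\). Add \(\psi(x)\) to \([x]\) with the label \(g\ell(x)\).

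For (2), write \(\mathcal R\) as an increasing union of relations \(\mathcal R_j\), each having classes of bounded size. Merge the blocks outside \(W\) which are contained in a common \(\mathcal R_j\)-class. To label a new block, enumerate its old blocks and multiply the labels of the \(i\)-th one on the right by \(c_i\), where \((c_i)\) is a fixed \(\ell(X)\)-separated sequence. Almost every \(x\notin W\cup T^{-1}W\) shares its new block with \(Tx\) once \(j\) is large. So a large \(j\) works.

For (3), partition \(X\) into \(M\) unions of blocks of equal measure. Take the one of largest \(\rho\)-measure and remove \(W\) from it to obtain \(Z\). Put \(U:=X\setminus(Z\cup W)\) and apply Lemma~\ref{lem:reach}. This proves the claim.

Start from the chart in which all points are spare. Each space arising in the construction contributes countably many tasks: (1) for all \(g\) and rational \(\epsilon\); (2) for all rational \(\epsilon\) and all \(T\) in a countable group generating its relation; and (3) for all \(M\) and a countable dense set of \(\rho\). By a diagonal enumeration, we carry out every task at some later stage.

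All the charts lift to \(\widetilde X:=X\times\prod_n\Omega_n\) with the product measure \(\widetilde\mu\), where the \(\Omega_n\) are the successive enlargements. By (1), the partial actions increase to an action of \(G\) on a conull set. It is free, since \(g.x=x\) forces \(g\ell(x)=\ell(x)\). By (2), its orbit relation is the product of \(\mathcal R\) with the tail relation of \(\prod_n\Omega_n\). The tail relation is ergodic and probability preserving, so invariant functions on the Maharam extension do not depend on the \(\Omega_n\)-coordinates. The product thus has the same Krieger flow as \(\mathcal R\), and it is isomorphic to \(\mathcal R\) by Fact~\ref{fct:Krieger}(1).

Finally, let \(\widetilde\mu(A)>0\) and \(M\ge3\). The measures treated in (3) are dense in \(\Prob(\widetilde\mu)\), so one of them has \(\rho(A)>1-M^{-2}\). For the corresponding \(U\), \(Z\) and \(a\) we have \(\rho_Z(A)\ge1-2/M\), and so
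\[\sup\nolimits_gg\widetilde\mu(A)\ge(a\ast\widetilde\mu)(A)\ge(a\ast\widetilde\mu_U)(A)-2/M\ge\rho_Z(A)-3/M\ge1-5/M.\]
As \(M\) is arbitrary, the action is SAT.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:flows} (first part)]
Let \(G\) be as in the theorem, and apply Proposition~\ref{prop:flows} to an infinite ICC quotient of \(G\). The resulting \(G\)-space is amenable and SAT, so Theorem~\ref{mthm:char} applies. By Fact~\ref{fct:Krieger}(1) this realizes every ergodic flow except the translation flow. That one is the Krieger flow of the one-point space, to which Theorem~\ref{mthm:char} applies as well.
\end{proof}

\subsection{An obstruction for free groups}

Let \(G\) be a finitely generated nonabelian free group, let \(\theta\) be admissible, and let \((X,\nu)\) be the Poisson boundary, with Krieger flow \((T_t)\) on \(Y\). The quotient map \(\Pi:X\times\mathbb R\to Y\) satisfies
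\begin{equation}\label{eq:Pi}
\Pi(x,t)=T_{\alpha_g(x)}\Pi(g.x,t)\quad\text{a.e., for every }g\in G.
\end{equation}
Let \(m\) be the image under \(\Pi\) of the product of \(\nu\) with Lebesgue measure on \([0,1]\). It is an absolutely continuous probability measure on \(Y\). We show that the flow has a quantitative recurrence property.

\begin{prop}\label{prop:free}
For every Borel set \(A\subset Y\),
\[\limsup_{L\to\infty}\,m\Big(\bigcup\nolimits_{L/3\le t\le L}T_tA\Big)\ge m(A).\]
\end{prop}

\begin{lem}\label{lem:count}
For every \(\epsilon>0\) there is \(C_\epsilon\) such that for all \(R>0\), the set \(S_R:=\{g:\nu(\alpha_g\le R)\ge\epsilon\}\) has at most \(C_\epsilon e^{2R}\) elements.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
The random walk converges almost surely to an infinite reduced word, whose law has no atoms; no moment condition is needed for this (see \cite{Kai}). This gives an equivariant map \(\xi:X\to\partial G\). Choose \(k\) such that every cylinder of length \(k\) has \(\xi_*\nu\)-measure at most \(\epsilon^2/6\), and let \(N\) be the cardinality of the ball of radius \(k\) in \(G\).

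For \(g\in S_R\), let \(E_g\) be the set of pairs \((x,x')\) with \(\alpha_g(x),\alpha_g(x')\le R\), such that no two of the words \(g^{-1},\xi(x),\xi(x')\) share a prefix of length \(k\). Then \(\nu^{\otimes2}(E_g)\ge\epsilon^2/2\), and so \(\nu^{\otimes2}(g.E_g)\ge e^{-2R}\epsilon^2/2\). For a pair in \(E_g\), the median of these three words in the Cayley tree is within distance \(k\) of \(e\). Hence the median of \(e,\xi(g.x),\xi(g.x')\) is within distance \(k\) of \(g\). It follows that each point of \(X\times X\) lies in at most \(N\) of the sets \(g.E_g\). Thus \(|S_R|\,e^{-2R}\epsilon^2/2\le N\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Let \(g\sim\theta^{\ast n}\), \(x\sim\nu\) and \(t\) uniform in \([0,1]\) be independent. Put \(L(g):=-\log\theta^{\ast n}(g)\). By nonamenability, \(L_n:=\min_gL(g)\to\infty\). Stationarity gives \(\theta^{\ast n}(g)\,g\nu\le\nu\), which means \(\alpha_g(x)\le L(g)\). On the other hand, grouping the elements \(g\) according to \(j=\lfloor L(g)\rfloor\) and using Lemma~\ref{lem:count}, for every \(\epsilon>0\) we get
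\[\mathbb P\big(\alpha_g(x)\le L(g)/3\big)\le\epsilon+\sum\nolimits_{j\ge\lfloor L_n\rfloor}e^{-j}\,C_\epsilon e^{2(j+1)/3}=\epsilon+o(1).\]
So \(L(g)/3\le\alpha_g(x)\le L(g)\) with probability tending to one. Both \(\Pi(x,t)\) and \(\Pi(g.x,t)\) have law \(m\), and the former is independent of \(g\). By \eqref{eq:Pi},
\[m(A)=\mathbb P\big(\Pi(g.x,t)\in A\big)\le\sup_{L\ge L_n}m\Big(\bigcup\nolimits_{L/3\le s\le L}T_sA\Big)+o(1).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:flows} (second part)]
Consider the two-sided paths \((w_j)_{j\in\mathbb Z}\) of the simple random walk on \(\mathbb Z^2\), with \(w_0\) distributed according to counting measure. The walk is irreducible and recurrent, so the shift is conservative and ergodic \cite[\S4.5]{Aa}. Let \((Y,T_t)\) be its suspension flow with constant roof \(1\).

Given an absolutely continuous probability measure \(m\) on \(Y\), choose a finite \(\Delta\subset\mathbb Z^2\) such that \(A:=\{w_0\in\Delta\}\) has \(m(A)>1/2\). A walk started in \(\Delta\) visits \(\Delta\) during \([L/3-1,L+1]\) with probability \(O(1/\log L)\). Indeed, the expected number of visits during \([L/3-1,2L+1]\) is bounded, while conditionally on that event it is at least a constant times \(\log L\). Applying this to the reversed path and using absolute continuity, we get
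\[m\Big(A\cap\bigcup\nolimits_{L/3\le t\le L}T_tA\Big)\longrightarrow0.\]
The limit superior in Proposition~\ref{prop:free} is therefore at most \(1-m(A)<m(A)\). So this flow is not the Krieger flow of a Poisson boundary of \(G\).
\end{proof}

This obstruction does not extend to all boundary actions. The group \(G\) maps onto the lamplighter group. Lifting the measures of Theorem~\ref{mthm:flows} to fully supported measures on \(G\), we see that every ergodic flow is the Krieger flow of a factor of a Poisson boundary of \(G\).

\smallskip

Our step distributions have infinite support, which by \cite{INO} is unavoidable for type \(\III_0\) on hyperbolic groups. The construction gives no control of their entropy, and we leave the following open.

\begin{prob}
Is there a countable group with an admissible measure of finite entropy, or even of finite support, whose Poisson boundary is of type \(\III_0\)?
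\end{prob}

\section{Harnack's inequality for compactly supported measures}\label{sct:Harnack}

The proof of \cite[Thm.~1.3]{AB} uses a bounded convolution power of the density, which need not exist when \(p=1\). Instead, we show that local averages of a harmonic function grow at most exponentially, and use this to absorb the unbounded part of the density.

\begin{proof}[Proof of Theorem~\ref{mthm:Harnack}]
Let \(u\) be a positive \(\theta\)-harmonic function with \(u(e)=1\). All constants below are independent of \(u\).

We begin with a covering argument as in \cite[\S6]{AB}. The convolution square of \(\min\{d\theta/dm_G,1\}\) is continuous and nonzero, so \(\theta^{\ast2}\ge c\,m_G|_O\) for some \(c>0\) and some nonempty open set \(O\). The density of \(\theta^{\ast(n+2)}\) is then at least \(y\mapsto c\,\theta^{\ast n}(yO^{-1})\). These functions are lower semicontinuous, and by admissibility one of them is positive at any given point. So, on a compact set \(Q\), Haar measure is dominated by a finite linear combination of convolution powers of \(\theta\). By harmonicity,
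\begin{equation}\label{eq:L1}
\int_Qu(gh)\,dm_G(h)\le C_Q\,u(g),\quad g\in G.
\end{equation}

Let \(V\) be a compact symmetric identity neighborhood containing the support of \(\theta\), so that \(G=\bigcup_nV^n\). Put \(I_n(g):=\int_{V^n}u(gh)\,dm_G(h)\). For \(n\ge1\) and \(x\in V^{n+1}\), the set \(V^n\cap xV^3\) contains a left translate of \(V\). Therefore
\[m_G(V)\,I_{n+1}(g)\le\int_{V^n}\int_{V^3}u(gyz)\,dm_G(z)\,dm_G(y)\le C_{V^3}\,I_n(g).\]
Thus \(I_{n+1}\le C^nI_1\) for some \(C\ge1\). Let \(D\ge1\) be the maximum of the modular function on \(V\). For \(h\in V^n\), both \(hV\) and \(Vh\) lie in \(V^{n+1}\), so
\begin{equation}\label{eq:growth}
I_1(gh)\le C^nI_1(g)\quad\text{and}\quad\int_Vu(gvh)\,dm_G(v)\le(CD)^nI_1(g).
\end{equation}

Split \(\theta=\theta_1+\theta_2\) into positive measures, where \(\theta_1\) has density at most some \(M\), and \(\|\theta_2\|\le1/(2CD)\). Then \(u(g)\le MI_1(g)+\int u(gh)\,d\theta_2(h)\). Iterating and using the first bound in \eqref{eq:growth},
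\[u(g)\le2MI_1(g)+r_n(g),\quad\text{where}\quad r_n(g):=\int_Gu(gh)\,d\theta_2^{\ast n}(h).\]
By the second bound, \(\int_Vr_n(gv)\,dm_G(v)\le2^{-n}I_1(g)\) for every \(g\). Hence \(r_n\to0\) almost everywhere, and \(u\le2MI_1\) almost everywhere. Since \(\theta\ll m_G\), for \emph{every} \(g\in V^n\) we obtain from \eqref{eq:growth} and \eqref{eq:L1} that
\[u(g)=\int_Gu(gh)\,d\theta(h)\le2M\int_GI_1(gh)\,d\theta(h)\le2MC^{n+1}I_1(e)\le2MC^{n+1}C_V.\]
So \(\mathfrak m_\theta\) is bounded on compact sets.

Each such \(u\) is now locally bounded, hence continuous by harmonicity and the \(L^1\)-continuity of translations. Thus \(\mathfrak m_\theta\) is lower semicontinuous, and \(\int\mathfrak m_\theta\,d\theta<\infty\). By \cite[Thm.~1.4]{AB}, this integrability implies that \((G,\theta)\) has a universal compact Radon--Nikodym model.
\end{proof}

\end{document}
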